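\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Sharp tangential Carleson conditions]{Approximate Green functions and sharp tangential Carleson conditions for the elliptic measure}
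\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $\R^{d+1}_+$ and in $\R^n\setminus\R^d$, we determine how much the coefficients of an elliptic operator may oscillate parallel to the boundary, when nothing is assumed in the transversal directions. Let $\alpha$ be the tangential oscillation of the last $n-d$ rows of the matrix on Whitney regions. A Carleson condition on $\alpha^2\log^2(1/\alpha)$ implies that the elliptic measure is $A_\infty$. If $\alpha$ is the tangential oscillation of the whole matrix, then $\alpha^2\log(1/\alpha)$ is enough. Both gauges are optimal: any smaller one allows a singular elliptic measure. We also prove the Dahlberg--Kenig--Pipher theorem in higher codimension, on all uniformly rectifiable sets and with no structural assumption on the matrix.
\end{abstract}

\maketitle

\noindent{\bf Key words:} elliptic measure, $A_\infty$-absolute continuity, Green function with pole at infinity, Carleson measures, higher codimension.

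\tableofcontents

\section{Introduction}

\subsection{History and motivation}

Let $1\le d\le n-1$ and $k:=n-d$. We write $\R^k_*$ for $(0,\infty)$ if $k=1$ and for $\R^k\setminus\{0\}$ if $k\ge2$. On $\Omega=\{(x,t)\in\R^d\times\R^k_*\}$ we consider the operators
\[
L=-\diver |t|^{d+1-n}\A\nabla,\qquad \A=\begin{pmatrix}\A_1&\A_2\\ \A_3&\A_4\end{pmatrix},
\]
where $\A_4$ has size $k\times k$. The matrix $\A$ is real, Borel measurable, and {\em elliptic}, which means that
\begin{equation}\label{ell}
\A\xi\cdot\xi\ge C_L^{-1}|\xi|^2\quad\text{and}\quad|\A\xi|\le C_L|\xi|\qquad\text{for all vectors }\xi.
\end{equation}
For $k\ge2$, the theory of these operators and of their elliptic measure $\omega_L$ is due to David, Feneuil, and Mayboroda \cite{DFM1}. We ask when $\omega_L$ is $A_\infty$ with respect to the Lebesgue measure on $\R^d$, the property that governs the solvability of the Dirichlet problem in $L^p$ for large $p$.

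Ellipticity alone allows $\omega_L$ to be singular \cite{CFK,MM}. In codimension one, most sufficient conditions restrict the dependence on $t$. The matrix may be independent of $t$ \cite{HKMP}, or $\partial_t\A$ may satisfy an $L^1$ Carleson-type condition \cite{Ul}. It may also satisfy the Dahlberg--Kenig--Pipher (DKP) condition, a Carleson condition on its full gradient \cite{KP,DPP}; see \cite{HMMTZ} for rough domains. Carleson perturbations preserve $A_\infty$ \cite{FKP,FP}, and some rapidly oscillating locally periodic matrices are treated in \cite{DGMQ}.

In higher codimension, the known results impose an algebraic structure. In \cite{DFM2,FMZ} the first $d$ rows of $\A$ are arbitrary, but $\A_4$ is a Carleson perturbation of $bI_k$, for a {\em scalar} DKP function $b$. The Green function estimates of \cite{DLM} have a similar restriction. On uniformly rectifiable sets, the results of \cite{DM,F2,FL} concern $\A=I$.

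Our starting point is the article \cite{F1} of Feneuil. He showed that the Green function with pole at infinity of \cite{DEM} is comparable to $|t|$ when the last $k$ rows of $\A$ do not depend on $x$. His main theorem deduces $\omega_L\in A_\infty$ when, up to perturbations, $\A_3=0$ and $\A_4=b\T_4$. Here $b$ is again a scalar DKP function, and $\T_4$ either is independent of $x$ or satisfies $\T_4^T\nabla|t|=h(|t|)\nabla|t|$.

This raises two questions. Since the dependence on $t$ is free in Feneuil's models, is a Carleson condition on the oscillation in $x$ alone sufficient? And does the DKP condition imply $\omega_L\in A_\infty$ in higher codimension, without any structure? We answer both.

\subsection{Presentation of the results}

Let $\Gamma=\partial\Omega$ and $\delta=\dist(\cdot,\Gamma)$. We write $f\in CM$ if
\[
\int_{B\cap\Omega}|f|^2\delta^{d-n}\,dX\le Cr^d
\]
for every ball $B$ of radius $r$ centered on $\Gamma$. We write $f\in\wt{CM}$ if $X\mapsto\sup_{B(X,\delta(X)/4)}|f|$ is in $CM$. Balls in $\R^d$ are denoted by $\Delta(x,r)$, and
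\[
S_j:=\{t\in\R^k_*:\ 2^{j-1}<|t|\le2^j\},\qquad j\in\Z.
\]
The {\em tangential oscillation} of a bounded function $F$ on $\R^d\times\R^k_*$ is
\[
\alpha_j[F](x):=\sup\big\{|F(y,t)-F(z,t)|:\ y,z\in\Delta(x,2^j),\ t\in S_j\big\}.
\]
It only compares points with the same $t$. For a nondecreasing $\Phi:[0,\infty)\to[0,\infty)$, we say that $F$ satisfies the {\em tangential Carleson condition} $TC(\Phi)$ if
\begin{equation}\label{TC}
\sup_{x\in\R^d,\,r>0}\ \sum_{2^j\le r}\fint_{\Delta(x,r)}\Phi\big(\alpha_j[F](y)\big)\,dy<\infty.
\end{equation}
The relevant gauges turn out to be
\[
\Phi_p(s):=s^2\log^p(e+1/s),\qquad p=1,2.
\]

\begin{theorem}\label{Main1}
Let $L=-\diver|t|^{d+1-n}\A\nabla$, with $\A$ elliptic. Assume that
\begin{equation}\label{decomp}
\A=b\A^0+\cC+\T,
\end{equation}
where all the terms are bounded, the block $\A^0_4$ is elliptic, $b$ is a scalar function with $\inf b>0$, $\T$ is antisymmetric, and
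\begin{equation}\label{pert}
|t|\nabla b\in CM,\qquad\cC\in\wt{CM},\qquad|t|^{k}\diver(|t|^{1-k}\T)\in CM.
\end{equation}
Let $\cR=(\A^0_3,\A^0_4)$ be the last $k$ rows of $\A^0$. If $(\A^0_4)^Tt=h(x,|t|)\,t$ for a scalar function $h$, we also allow $\cR=(\A^0)^T\nabla|t|$. Assume one of the following conditions.
\begin{enumerate}[\em (a)]
\item $\A^0$ is elliptic and $\A^0\in TC(\Phi_1)$.
\item $\cR\in TC(\Phi_2)$.
\item $\cR(x,t)=\mathbf R(t,\mathbf b(x,t))$, where $\mathbf R(t,\cdot)$ is Lipschitz uniformly in $t$, and $\mathbf b$ is a locally Lipschitz vector-valued function with $|t|\nabla\mathbf b\in\wt{CM}$.
\end{enumerate}
Then bounded solutions satisfy the Carleson estimate \eqref{CME} below, and $\omega_L$ is $A_\infty$ with respect to the Lebesgue measure on $\R^d$.
\end{theorem}

\noindent{\em Remarks.}
\begin{enumerate}[(i)]
\item The essential case is $\A=\A^0$. The terms $b$, $\cC$, $\T$ form a generalized Carleson perturbation in the sense of \cite{FP}. The divergence of a matrix is taken column by column.
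\item The main theorem of \cite{F1} (Theorem 1.21 there, with $\T_4$ elliptic) corresponds to the case $\alpha_j[\cR]\equiv0$ of (b). In its notation, take $\A^0_3=0$, $\A^0_4=\T_4$, and $\T=\left(\begin{smallmatrix}0&-\B_3^T\\ \B_3&0\end{smallmatrix}\right)$.
\item Condition (c) replaces the scalar factor of \cite{F1} by a matrix: $\cR$ may be any sum of products of bounded DKP matrices and bounded $x$-independent matrices.
\item To our knowledge, the theorem is new even in the half-plane.
\end{enumerate}

One might expect the gauge $s^2$ to be enough, as it is in the DKP condition. This is false, and neither logarithmic factor can be improved.

\begin{theorem}\label{Main2}
Let $1\le d\le n-1$ and $p\in\{1,2\}$. Let $\Phi\ge0$ be nondecreasing, with $\liminf_{s\to0}\Phi(s)/\Phi_p(s)=0$. There is an elliptic matrix $\A\in C^\infty(\Omega)$ such that $\omega_L$ is singular with respect to the Lebesgue measure, although
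\begin{equation}\label{cost}
\sum_{j\in\Z}\Phi\Big(2^{j+1}\sup_{\R^d\times S_j}|\nabla_xF|\Big)<\infty,
\end{equation}
where $F=\A$ if $p=1$, and $F=(\A_3,\A_4)$ if $p=2$.
\end{theorem}

In particular, $|t|\nabla_x\A\in\wt{CM}$ does not imply absolute continuity. Since \eqref{cost} implies $F\in TC(\Phi)$, the two theorems settle the first question.

\begin{corollary}
Let $1\le d\le n-1$, and let $\Phi\ge0$ be nondecreasing.
\begin{enumerate}[\em (1)]
\item We have $\omega_L\in A_\infty$ for all elliptic $\A\in TC(\Phi)$ if and only if
\[
\liminf_{s\to0}\frac{\Phi(s)}{s^2\log(1/s)}>0.
\]
\item We have $\omega_L\in A_\infty$ for all elliptic $\A$ with $(\A_3,\A_4)\in TC(\Phi)$ if and only if
\[
\liminf_{s\to0}\frac{\Phi(s)}{s^2\log^2(1/s)}>0.
\]
\end{enumerate}
\end{corollary}

Theorem \ref{Main1}(c) answers the second question for flat boundaries, but flatness is not needed. Let $\Gamma\subset\R^n$ be $d$-Ahlfors regular, that is, the support of a measure $\sigma$ such that $\sigma(B(x,r))\approx r^d$ for all $x\in\Gamma$ and $r>0$. For $\beta>0$, the smooth distance of \cite{DFM2} is
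\[
D_\beta(X):=\Big(\int_\Gamma|X-y|^{-d-\beta}\,d\sigma(y)\Big)^{-1/\beta}\approx\delta(X).
\]
A matrix $\A$ satisfies the {\em weak DKP condition} if
\begin{equation}\label{wDKP}
X\longmapsto\inf_{M\text{ constant}}\Big(\fint_{B(X,\delta(X)/2)}|\A-M|^2\Big)^{1/2}\quad\text{is in }CM.
\end{equation}
By the Poincar\'e inequality, this holds when $\delta\nabla\A\in CM$.

\begin{theorem}\label{Main3}
Let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $d\le n-2$, let $\Omega=\R^n\setminus\Gamma$, and let $\beta>0$. If $\A$ is elliptic and satisfies \eqref{wDKP}, then the elliptic measure of $L=-\diver D_\beta^{d+1-n}\A\nabla$ belongs to $A_\infty(\sigma)$. When $\Gamma=\R^d$ and $\sigma$ is the Lebesgue measure, it is enough that the last $n-d$ rows of $\A$ satisfy \eqref{wDKP}.
\end{theorem}

The case $\A=I$ is the theorem of David and Mayboroda \cite{DM} and of Feneuil \cite{F2}. We do not consider purely tangential conditions on non-flat boundaries.

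Let us explain informally where the logarithms come from. Seen from height $2^j$, the coefficients at lower heights act like a displacement $h_j(x)$ of the boundary. If the whole matrix is almost independent of $x$, an affine displacement is harmless, and only the distance from $h_j$ to affine functions matters. If the first $d$ rows are arbitrary, they can exploit the slope of $h_j$, and this costs a second logarithm.

Section \ref{S2} reduces the $A_\infty$ property to the construction of an approximate Green function, and gives a way to recognize one from its flux. Section \ref{S3} studies how $x$-independent Green functions depend on the coefficients. Theorems \ref{Main1}, \ref{Main3}, and \ref{Main2} are proved in Sections \ref{S4}, \ref{S5}, and \ref{S6}, respectively. The constants implicit in $\lesssim$ and $\approx$ depend only on the dimensions and on the constants in the hypotheses.

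\section{General results on approximate Green functions}\label{S2}

In this section, either $\Omega=\R^{d+1}_+$ and $\sigma$ is the Lebesgue measure on $\Gamma=\R^d$, or $\Omega=\R^n\setminus\Gamma$ with $\Gamma$ Ahlfors regular of dimension $d\le n-2$. In both cases $\Omega$ has corkscrew points and Harnack chains \cite[Lemmas 2.1 and 11.6]{DFM1}. We set $w:=\delta^{1-k}$ and $L=-\diver w\A\nabla$. The letter $B$ denotes a ball centered on $\Gamma$, and $r$ is its radius. We use the following known criterion.

\begin{theorem}[\cite{KKPT}, {\cite[Theorem 8.9]{DFM2}}, {\cite[Theorem 1.22]{FP}}]\label{ThCME}
Let $\A$ be elliptic. Assume that every bounded weak solution of $Lu=0$ in $\Omega$ satisfies, for all $B$,
\begin{equation}\label{CME}
\int_{B\cap\Omega}|\nabla u|^2\delta\,w\,dX\le Cr^d\|u\|_\infty^2.
\end{equation}
Then $\omega_L\in A_\infty(\sigma)$.
\end{theorem}

\begin{definition}
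A vector field $V\in L^2_{loc}(\Omega)$ is {\bf almost divergence free} if
\begin{equation}\label{adf}
\Big|\int_\Omega V\cdot\nabla\varphi\Big|\le Cr^{d/2}\Big(\int_\Omega|\nabla\varphi|^2\delta\,w\Big)^{1/2}\qquad\text{for all $B$ and }\varphi\in C_c^\infty(B\cap\Omega).
\end{equation}
An {\bf approximate Green function} for a bounded matrix $\A$ is a function $G\in W^{1,2}_{loc}(\Omega)$ such that $G\approx\delta$, $\fint_{B(X,\delta(X)/2)}|\nabla G|^2\lesssim1$ for $X\in\Omega$, and $w\A^T\nabla G$ is almost divergence free.
\end{definition}

By the Cauchy--Schwarz inequality, $wE$ is almost divergence free whenever $E\in CM$. The next lemma is a variant of the integration by parts in \cite{KP,F1,F2}.

\begin{lemma}\label{lemCME}
If an elliptic matrix $\A$ has an approximate Green function, then \eqref{CME} holds.
\end{lemma}

\begin{proof}
Let $\|u\|_\infty\le1$ and $0<s<r$. Choose a Lipschitz function $0\le\Psi\le1$ with compact support in $2B\cap\Omega$, such that $\Psi=1$ on $B\cap\Omega\cap\{\delta\ge s\}$ and $|\nabla\Psi|\lesssim r^{-1}+s^{-1}\1_{\{\delta\le s\}}$. Summing over Whitney balls gives $\int_{2B\cap\Omega\cap\{\delta\le\tau\}}(1+|\nabla G|)w\lesssim\tau r^d$ for $\tau\le2r$. Hence
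\begin{equation}\label{cut}
\int_\Omega\big(\delta|\nabla\Psi|^2+|\nabla\Psi||\nabla G|\big)w\lesssim r^d.
\end{equation}
Let $I:=\int|\nabla u|^2\Psi^2\delta w$, which is finite. We test the equation with $u\Psi^2G$ and get
\begin{align*}
I\lesssim\int\A\nabla u\cdot\nabla u\,\Psi^2Gw
={}&-2\int\A\nabla u\cdot\nabla\Psi\,u\Psi Gw+\int\A\nabla\Psi\cdot\nabla G\,u^2\Psi w\\
&-\frac12\int w\A^T\nabla G\cdot\nabla(u^2\Psi^2).
\end{align*}
By density, \eqref{adf} applies to $\varphi=u^2\Psi^2$. With \eqref{cut}, we obtain $I\lesssim r^{d/2}I^{1/2}+r^d$. Thus $I\lesssim r^d$, and we let $s\to0$.
\end{proof}

\begin{lemma}\label{lemPert}
Let $\Gamma=\R^d$, and let $\A$, $\A^0$, $b$, $\cC$, $\T$ be as in \eqref{decomp}--\eqref{pert}. If $G$ is an approximate Green function for $\A^0$, then $\wt G:=G/b$ is one for $\A$.
\end{lemma}

\begin{proof}
The bounds on $\wt G$ and $\nabla\wt G$ follow from those on $G$ and $b$. We have
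\[
\A^T\nabla\wt G=(\A^0)^T\nabla G-\wt G(\A^0)^T\nabla b+\cC^T\nabla\wt G+\T^T\nabla\wt G.
\]
The second and third terms are in $CM$. For the last one, antisymmetry gives
\[
\int w\T^T\nabla\wt G\cdot\nabla\varphi=-\int\wt G\,\diver(w\T)\cdot\nabla\varphi,
\]
and $w^{-1}\wt G\diver(w\T)\in CM$.
\end{proof}

We now fix some cut-off functions. Let $D$ be a regularized distance, so that $\delta\le D\lesssim\delta$ and $|\nabla D|+\delta|\nabla^2D|\lesssim1$. We take $D=|t|$ when $\Gamma=\R^d$. Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Set
\[
\zeta_j:=\zeta(2^{-j}D),\qquad\Theta_j:=\zeta_j-\zeta_{j-1}\ge0.
\]
Then $\sum_j\Theta_j=1$ on $\Omega$.

Let $\{x_Q\}_{Q\in\D_j}$ be a maximal $2^j$-separated subset of $\Gamma$. For $Q\in\D_j$, put $\ell(Q):=2^j$ and $B_Q:=B(x_Q,3\ell(Q))$. Choose nonnegative functions $\psi_Q\in C_c^\infty(B_Q)$ such that $|\nabla^2\psi_Q|\lesssim\ell(Q)^{-2}$ and $\sum_{Q\in\D_j}\psi_Q=1$ on $\{\delta\le2^j\}\supset\supp\zeta_j$. The Whitney region of $Q$ is
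\[
W_Q:=\{X\in\Lambda B_Q\cap\Omega:\ \delta(X)>\ell(Q)/\Lambda\},
\]
where $\Lambda\ge100$ is so large that $W_Q$ contains $B_Q\cap\Omega\cap\supp\Theta_j$ and $|W_Q|\approx\ell(Q)^n$. We write $W_Q^*$ for the same region with a sufficiently larger constant.

A family of numbers $(e_Q)$ is a {\em Carleson family} if
\[
\sum_{x_Q\in B,\ \ell(Q)\le r}e_Q^2\,\ell(Q)^d\lesssim r^d\qquad\text{for all }B.
\]
In that case $\sum_Qe_Q\1_{W_Q}\in CM$.

The next lemma says that a vector field is almost divergence free if its divergence is small inside $\Omega$ and is weakly close to $\sigma$ at most scales.

\begin{lemma}\label{lemFlux}
Let $V\in L^2_{loc}(\Omega)$ be integrable on bounded subsets of $\Omega$. Assume that $\delta w^{-1}\diver V\in CM$, and that
\[
\nu_Q:=\ell(Q)^{-d}\sup\Big\{\Big|\int_\Omega V\cdot\nabla f+\int_\Gamma f\,d\sigma\Big|:\ f\in C_c^\infty(B_Q),\ |\nabla^2f|\le\ell(Q)^{-2}\Big\}
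\]
is a Carleson family. Then $V$ is almost divergence free.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(B\cap\Omega)$. Set $\varphi_Q:=\fint_{W_Q}\varphi$ and $o_Q:=\ell(Q)(\fint_{W_Q^*}|\nabla\varphi|^2)^{1/2}$. These numbers vanish except for finitely many $Q$, all of which satisfy $x_Q\in CB$ and $\ell(Q)\le Cr$. Moreover,
\begin{equation}\label{oQ}
\sum_Qo_Q^2\,\ell(Q)^d\lesssim\int|\nabla\varphi|^2\delta w.
\end{equation}
Define $\varphi_j:=\sum_{Q\in\D_j}\varphi_Q\psi_Q$ and $\wt\varphi:=\sum_j\Theta_j\varphi_j$. Then
\[
\varphi-\wt\varphi=\sum_j\sum_{Q\in\D_j}\Theta_j\psi_Q(\varphi-\varphi_Q)\quad\text{in }\Omega.
\]
The Poincar\'e inequality along Harnack chains gives $\int_\Omega|\varphi-\wt\varphi|^2\delta^{-1}w\lesssim\sum o_Q^2\ell(Q)^d$. By the hypothesis on $\diver V$,
\[
\Big|\int_\Omega V\cdot\nabla(\varphi-\wt\varphi)\Big|=\Big|\int_\Omega(\varphi-\wt\varphi)\diver V\Big|\lesssim r^{d/2}\Big(\sum_Qo_Q^2\,\ell(Q)^d\Big)^{1/2}.
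\]
Next, a summation by parts gives $\wt\varphi=\sum_Qf_Q$, where $f_Q:=\zeta_j\psi_Q(\varphi_j-\varphi_{j+1})$ for $Q\in\D_j$. Both partitions of unity sum to $1$ on $\supp\zeta_j$, so $f_Q$ does not change if we subtract the constant $\varphi_Q$ from $\varphi$. Hence $|\nabla^2f_Q|\lesssim o_Q\ell(Q)^{-2}$, again by the Poincar\'e inequality. Since $\wt\varphi=0$ on $\Gamma$,
\[
\Big|\int_\Omega V\cdot\nabla\wt\varphi\Big|=\Big|\sum_Q\Big(\int_\Omega V\cdot\nabla f_Q+\int_\Gamma f_Q\,d\sigma\Big)\Big|\lesssim\sum_Q\nu_Q\,o_Q\,\ell(Q)^d.
\]
We conclude by the Cauchy--Schwarz inequality and \eqref{oQ}.
\end{proof}

\section{Stability of \texorpdfstring{$x$}{x}-independent Green functions}\label{S3}

In this section all the functions depend only on $t\in\R^k_*$, and $w=|t|^{1-k}$. We write
\[
\|F\|_j:=\Big(\fint_{S_j}|F|^2\,dt\Big)^{1/2},\qquad\text{so that}\quad\int_{S_j}|F|^2w\,dt\approx2^j\|F\|_j^2.
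\]
The test functions below are not required to vanish at the origin.

\begin{lemma}\label{lemT}
Let $M(t)$ be an elliptic $k\times k$ matrix. There is $\eta\in(0,1)$, which depends only on $k$ and the ellipticity constant, such that the following holds.
\begin{enumerate}[\em (1)]
\item There is a function $g_M\approx|t|$, with $\|\nabla g_M\|_j\lesssim1$, such that
\[
\int_{\R^k_*}M^T\nabla g_M\cdot\nabla f\,w\,dt=-f(0)\qquad\text{for }f\in C_c^\infty(\R^k).
\]
\item If $\sup_j\|F\|_j<\infty$, there is a function $v\in W^{1,2}_{loc}(\R^k_*)$, unique up to an additive constant, such that $\sup_j\|\nabla v\|_j<\infty$ and
\begin{equation}\label{eqv}
\int_{\R^k_*}M^T\nabla v\cdot\nabla f\,w\,dt=\int_{\R^k_*}F\cdot\nabla f\,w\,dt\qquad\text{for }f\in C_c^\infty(\R^k).
\end{equation}
It satisfies
\begin{equation}\label{kernel}
\|\nabla v\|_j\lesssim\sum_{i\in\Z}2^{-\eta|i-j|}\min(1,2^{i-j})\,\|F\|_i.
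\end{equation}
\end{enumerate}
\end{lemma}

The important feature of \eqref{kernel} is that the influence of the lower layers decays with an exponent strictly larger than $1$. Note also that (2) implies the uniqueness of $g_M$.

\begin{proof}
If $k=1$, then $g_M=\int_0^tM^{-1}$ and $v'=F/M$. So let $k\ge2$.

\smallskip
\noindent{\bf Step 1: The flux.} Let $v$ solve $\diver wM^T\nabla v=0$ in a punctured ball centered at $0$, with $\nabla v\in L^2(w)$. Let $f$ be a test function in that ball. If $f(0)=0$, we test the equation with $(1-\zeta_i)f$ and let $i\to-\infty$, which gives $\int M^T\nabla v\cdot\nabla f\,w=0$. So there is a number $\mathrm{fl}(v)$ such that $\int M^T\nabla v\cdot\nabla f\,w=-\mathrm{fl}(v)f(0)$ for all $f$. The choice $f=\zeta_j$ shows that
\begin{equation}\label{fl}
|\mathrm{fl}(v)|\lesssim\|\nabla v\|_j\qquad\text{whenever $S_j$ lies in the ball.}
\end{equation}

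By \cite[Lemma 3.1]{F1}, there is a solution $g\approx|t|$ in $\R^k_*$, and $\|\nabla g\|_j\lesssim1$ by Caccioppoli's inequality. The function $f=\min\{(1-g)_+,\frac12\}$ has compact support and is constant near $0$, so it is an admissible test function. Hence $\mathrm{fl}(g)=2\int M^T\nabla f\cdot\nabla f\,w$. On each ray, $f$ goes from $\frac12$ to $0$ within a bounded distance, so $\mathrm{fl}(g)\gtrsim1$. Together with \eqref{fl}, this shows that $g_M:=g/\mathrm{fl}(g)$ satisfies (1).

\smallskip
\noindent{\bf Step 2: Decay.} Let $v$ be as in Step 1 in $\{0<|t|<R\}$, with $\mathrm{fl}(v)=0$. We claim that
\begin{equation}\label{decay}
\|\nabla v\|_j\lesssim\Big(\frac{2^j}R\Big)^\eta\Big(\frac1R\int_{|t|<R}|\nabla v|^2w\Big)^{1/2}\qquad\text{for }2^j\le R.
\end{equation}
We may assume that $R=1$ and that the integral equals $1$. By the Poincar\'e and Moser inequalities, the oscillation of $v$ on $\overline{S_j}$ is at most $C2^{j/2}$ for $j\le-1$. So $v$ has a limit at $0$, which we may take to be $0$, and $|v|\lesssim1$ on $\{|t|\le\frac12\}$.

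For $s\le\frac12$, let $\lambda^-_s$ and $\lambda^+_s$ be the minimum and the maximum of $v/g_M$ on $\{|t|=s\}$. By the maximum principle, $\lambda_s^+g_M-v$ and $v-\lambda_s^-g_M$ are nonnegative in $\{|t|<s\}$. We apply the Harnack inequality to both functions on the connected sphere $\{|t|=s/2\}$ and add the results. This gives $\lambda^+_{s/2}-\lambda^-_{s/2}\le2^{-\eta}(\lambda^+_s-\lambda^-_s)$ for some $\eta\in(0,1)$. Hence $|v-\lambda g_M|\lesssim|t|^{1+\eta}$ for some $\lambda\in\R$, and $\|\nabla(v-\lambda g_M)\|_j\lesssim2^{\eta j}$ by Caccioppoli's inequality. Since $\mathrm{fl}(v-\lambda g_M)=-\lambda$, the bound \eqref{fl} forces $\lambda=0$. This proves \eqref{decay}.

Letting $R\to\infty$ in \eqref{decay} gives the uniqueness in (2).

\smallskip
\noindent{\bf Step 3: Duality.} For $F\in L^2(w)$, the Lax--Milgram theorem in the space $\{v\in W^{1,2}_{loc}(\R^k_*):\nabla v\in L^2(w)\}/\R$ gives a solution of \eqref{eqv}. The operator $T_M:F\mapsto\nabla v$ is bounded on $L^2(w)$, and its adjoint is $T_{M^T}$. By \eqref{decay},
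\[
\|\1_{S_j}T_M\1_{S_i}\|_{L^2(w)\to L^2(w)}\lesssim2^{-(\frac12+\eta)|i-j|}
\]
for $j\le i$. By duality, the same bound holds for $j>i$. In terms of averages, it reads
\[
\|T_M(\1_{S_i}F)\|_j\lesssim2^{-\eta|i-j|}\min(1,2^{i-j})\|F\|_i.
\]
If $\sup_i\|F\|_i<\infty$, the series $\sum_iT_M(\1_{S_i}F)$ therefore converges in $L^2(\{|t|<R\},w)$ for every $R$. Its sum is the gradient of the required function.
\end{proof}

Now let $\B(t)$ be an elliptic $n\times n$ matrix. We set $v^0:=g_{\B_4}$. For $1\le l\le d$, let $v^l$ be the solution of \eqref{eqv} with $M=\B_4$ and $F=-\B_2^Te_l$. These are correctors, as in homogenization \cite{AL}: the function $x_l+v^l(t)$ solves the adjoint equation. Since $F$ is bounded, Moser's estimate bounds the oscillation of $v^l$ on $\overline{S_j}$ by $C2^j$. We can thus normalize $v^l$ so that $|v^l|\lesssim|t|$. With the convention $e_0=0\in\R^d$, we define, for $0\le l\le d$,
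\[
Y^l:=(e_l,\nabla_tv^l),\qquad V^l:=w\B^TY^l=:(H^l,N^l)\in\R^d\times\R^k.
\]
Then $\|Y^l\|_j\lesssim1$, and for $f\in C_c^\infty(\R^k)$,
\begin{equation}\label{N}
\int N^0\cdot\nabla f\,dt=-f(0),\qquad\int N^l\cdot\nabla f\,dt=0\quad\text{if }l\ge1.
\end{equation}

\begin{corollary}\label{corStab}
If $\wt\B(t)$ is another elliptic matrix, with associated fields $\wt Y^l$ and $\wt V^l$, then
\[
\|Y^l-\wt Y^l\|_j+\|w^{-1}(V^l-\wt V^l)\|_j\lesssim\sum_i2^{-\eta|i-j|}\min(1,2^{i-j})\sup_{S_i}|\B-\wt\B|.
\]
\end{corollary}

\begin{proof}
By \eqref{N}, the function $v^l-\wt v^l$ solves \eqref{eqv}, where $M=\B_4$ and $F$ consists of the last $k$ components of $(\wt\B-\B)^T\wt Y^l$. Apply \eqref{kernel}.
\end{proof}

\section{Proof of Theorem \ref{Main1}}\label{S4}

A {\em Carleson sequence} is a uniformly bounded sequence $(\epsilon_j)_{j\in\Z}$ of nonnegative functions on $\R^d$ such that $\sum_{2^j\le r}\int_{\Delta(x,r)}\epsilon_j^2\lesssim r^d$ for all $x$ and $r$. By Jensen's inequality, this property is preserved if we replace $\epsilon_j$ by $\sum_i2^{-\eta|i-j|}\epsilon_i$. It is also preserved if we convolve each $\epsilon_j$ with a probability measure on $\Delta(0,C2^j)$.

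We begin with the real variable lemma that produces the logarithms. Let $\F_j(x)$ be the set of Lipschitz functions $\psi$ on $\R^d$ that vanish outside $\Delta(x,2^j)$ and satisfy $|\nabla\psi|\le2^{-j(d+1)}$. For a vector-valued function $h$, set
\[
\gamma_j[h](x):=\sup_{\psi\in\F_j(x)}\Big|\int h\otimes\nabla\psi\Big|,\qquad
\beta_j[h](x):=\sup_{\psi\in\F_j(x),\ \int\psi=0}\Big|\int h\otimes\nabla\psi\Big|.
\]
These quantities vanish on constants and on affine functions, respectively.

\begin{lemma}\label{lemLog}
Let $|h_j|\lesssim2^j$, and assume that $u_j:=h_j-h_{j-1}$ is Lipschitz with $|\nabla u_j|\lesssim a_j\lesssim1$. Assume that
\begin{equation}\label{Phia}
\sum_{2^j\le r}\int_{\Delta(x,r)}\Phi_p(a_j)\lesssim r^d\qquad\text{for all $x$ and $r$.}
\end{equation}
If $p=1$, then $(\beta_j[h_j])$ and $(\gamma_j[h_j]^2)$ are Carleson sequences. If $p=2$, so is $(\gamma_j[h_j])$.
\end{lemma}

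\begin{proof}
Let $0\le c_m\le2^{-m}$ for $m\ge0$. Put $s_1=\sum c_m$, $s_2=(\sum c_m^2)^{1/2}$, and $s_\infty=\sup c_m$. We claim that
\begin{equation}\label{elem}
s_1^2\lesssim\sum_m\Phi_1(c_m)\lesssim\min\{\Phi_1(s_2),\Phi_2(s_\infty)\},\qquad s_1^4\lesssim\sum_mc_m^3\lesssim s_\infty^2.
\end{equation}
The terms with $m\le C\log(e+1/s_1)$ make up half of $s_1$. So $s_1^2\lesssim\log(e+1/s_1)\sum c_m^2$, and the first inequality follows because $c_m\le s_1$. For the bound by $\Phi_1(s_2)$, use $\Phi_1(c_m)\le2c_m^2\log(e+1/s_2)$ when $c_m\ge s_2^2$, and $\Phi_1(c_m)\lesssim c_m^{3/2}\le s_2^22^{-m/2}$ otherwise. For the bound by $\Phi_2(s_\infty)$, sum $\Phi_1(\min\{s_\infty,2^{-m}\})$ over $m$. The last pair of inequalities follows from H\"older's inequality, with $c_m\le c_m^{3/4}2^{-m/4}$, and from $c_m^3\le s_\infty^22^{-m}$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and let
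\[
\mathcal Sf(x):=\Big(\sum_j\ \sup_{\psi\in\F_j(x),\ \int\psi=0}\Big|\int f\psi\Big|^2\Big)^{1/2}.
\]
This is a discrete version of Wilson's intrinsic square function, which is bounded on $L^q$ for $1<q<\infty$ \cite{Wi}. So for $T=\mathcal M$ or $T=\mathcal S$,
\[
|\{Tf>2s\}|\lesssim s^{-3/2}\int_{|f|>s}|f|^{3/2}+s^{-3}\int_{|f|\le s}|f|^3.
\]
Integrating against $\Phi_p(s)\,ds/s$, we obtain
\begin{equation}\label{modular}
\int\Phi_p(Tf)\lesssim\int\Phi_p(|f|).
\end{equation}

Fix a ball $\Delta$ of radius $r$, and set $f_i:=\1_{2\Delta}\nabla u_i$. We have $h_j=\sum_{i\le j}u_i$. On $\Delta$, and for $2^i\le2^j\le r$,
\[
\beta_j[u_i]\le\gamma_j[u_i]\lesssim\min\{2^{i-j},\mathcal Mf_i\},\qquad\sum_{2^j\le r}\beta_j[u_i]^2\le(\mathcal Sf_i)^2.
\]
We apply \eqref{elem} with $m=j-i$, first for fixed $j$ and then for fixed $i$. On $\Delta$, this gives
\begin{align*}
\sum_{2^j\le r}\beta_j[h_j]^2&\lesssim\sum_{2^i\le2^j\le r}\Phi_1(\beta_j[u_i])\lesssim\sum_{2^i\le r}\Phi_1(\mathcal Sf_i),\\
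\sum_{2^j\le r}\gamma_j[h_j]^2&\lesssim\sum_{2^i\le2^j\le r}\Phi_1(\gamma_j[u_i])\lesssim\sum_{2^i\le r}\Phi_2(\mathcal Mf_i),\\
\sum_{2^j\le r}\gamma_j[h_j]^4&\lesssim\sum_{2^i\le2^j\le r}\gamma_j[u_i]^3\lesssim\sum_{2^i\le r}(\mathcal Mf_i)^2.
\end{align*}
It remains to integrate over $\Delta$, and to use \eqref{modular}, \eqref{Phia}, and the $L^2$ bound for $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
By Theorem \ref{ThCME} and Lemmas \ref{lemCME} and \ref{lemPert}, it suffices to construct an approximate Green function for $\A^0$.

\medskip
\noindent{\bf Step 1: The frozen operators.} In case (a), let $\A':=\A^0$. In cases (b) and (c), let
\begin{equation}\label{Aprime}
\A':=\begin{pmatrix}I_d&-(\A_3')^T\\ \A_3'&\A_4'\end{pmatrix}.
\end{equation}
Here $(\A_3',\A_4')=(\A^0_3,\A^0_4)$ for the first choice of $\cR$. For the second choice, which we call radial, $(\A_3',\A_4')=(|t|^{-2}tt^T\A^0_3,\,hI_k)$, where $t$ is a column vector. In all cases $\A'$ is elliptic. It is in $TC(\Phi_1)$ in case (a), it is in $TC(\Phi_2)$ in case (b), and it has the form described in (c) in the last case. Steps 1 to 4 construct an approximate Green function for $\A'$.

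Fix an even function $\phi\in C_c^\infty(\Delta(0,1))$ with $\phi\ge0$ and $\int\phi=1$. Let $P_j$ be the convolution in $x$ with $\phi_j:=2^{-jd}\phi(2^{-j}\cdot)$. Define $\B(\cdot,t):=P_j\A'(\cdot,t)$ for $t\in S_j$. Then $\B$ is elliptic and, with $\alpha_j:=\alpha_j[\A']$,
\begin{equation}\label{AB}
|\A'(x,t)-\B(x,t)|+2^j|\nabla_x\B(x,t)|\lesssim\alpha_j(x)\qquad\text{for }t\in S_j.
\end{equation}
For each $x$, Section \ref{S3} associates functions $v^l(x,\cdot)$, $Y^l(x,\cdot)$, and $V^l(x,\cdot)=(H^l,N^l)$ to the matrix $\B(x,\cdot)$. We set
\[
a_j:=\sum_i2^{-\eta|i-j|}\alpha_i,\qquad\bar v^l_j(x):=\fint_{S_j}v^l(x,t)\,dt,\qquad q^l_j(x):=\int_{|t|\le2^j}H^l(x,t)\,dt.
\]
Write $\|\cdot\|_j^*:=\|\cdot\|_j+\|\cdot\|_{j-1}$, and let $U$ be any of the functions $Y^l$, $w^{-1}V^l$, and $2^{-j}(v^l-\bar v^l_j)$. Corollary \ref{corStab}, the Poincar\'e inequality on $S_j\cup S_{j-1}$, and \eqref{AB} give
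\begin{equation}\label{tame}
\begin{split}
\|U(y,\cdot)-U(z,\cdot)\|_j^*&\lesssim\sum_i2^{-\eta|i-j|}\min(1,2^{i-j})\sup_{S_i}|\B(y,\cdot)-\B(z,\cdot)|\\
&\lesssim2^{-j}\int_{[y,z]}a_j\,d\mathcal H^1.
\end{split}
\end{equation}
In particular, $U$ has weak derivatives in $x$, and
\begin{equation}\label{tame2}
\|\nabla_xU(x,\cdot)\|_j^*\lesssim2^{-j}a_j(x)\qquad\text{for a.e. }x.
\end{equation}

\medskip
\noindent{\bf Step 2: The displacement.} Let $h_j:=(\bar v_j^l,q_j^l)_{0\le l\le d}$, $\beta_j:=\beta_j[h_j]$, and $\gamma_j:=\gamma_j[h_j]$. We claim that
\begin{equation}\label{claim}
\begin{split}
&(a_j),\ (\beta_j),\ (\gamma_j^2)\text{ are Carleson sequences in all cases,}\\
&(\gamma_j)\text{ is a Carleson sequence in cases (b) and (c).}
\end{split}
\end{equation}
We have $|h_j|\lesssim2^j$, and $|\nabla(h_j-h_{j-1})|\lesssim a_j$ by \eqref{tame2}. The function $\Phi_p$ is doubling and comparable to a convex function. So $\Phi_p(a_j)\lesssim\sum_i2^{-\eta|i-j|}\Phi_p(\alpha_i)$. Since the $\alpha_i$ are bounded, $\A'\in TC(\Phi_p)$ implies \eqref{Phia}. Lemma \ref{lemLog} now proves \eqref{claim} in cases (a) and (b).

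In case (c), the functions $o_i(x):=2^i\sup_{\Delta(x,2^{i+2})\times S_i}|\nabla\mathbf b|$ form a Carleson sequence, and $\alpha_i\lesssim o_i$. Let $y,z\in\Delta(x,2^j)$. If $i>j$, then $\sup_{S_i}|\B(y,\cdot)-\B(z,\cdot)|\lesssim o_i(y)$. If $i\le j$, we integrate $\nabla\mathbf b$ along paths that go radially up to $S_j$, then across, and then down. This gives
\[
\sup_{S_i}|\B(y,\cdot)-\B(z,\cdot)|\lesssim\sum_{i\le m\le j}\big(o_m(y)+o_m(z)\big).
\]
We apply the first line of \eqref{tame} to each term of $h_j=\sum_{m\le j}(h_m-h_{m-1})$. Since $\eta<1$, we get
\[
2^{-j}|h_j(y)-h_j(z)|\lesssim\sum_i2^{-\eta|i-j|}\big(o_i(y)+o_i(z)\big).
\]
Hence $\beta_j(x)\le\gamma_j(x)\lesssim\fint_{\Delta(x,2^j)}\sum_i2^{-\eta|i-j|}o_i$, and \eqref{claim} follows.

\medskip
\noindent{\bf Step 3: Construction of $G$.} Consider the Carleson sequence
\[
\epsilon_j:=a_j+P_{j-1}a_j+\beta_j+\gamma_j^2.
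\]
The definitions of $\gamma_j$ and $\beta_j$ give
\begin{equation}\label{Ph}
\begin{gathered}
|\nabla P_jh_j|\lesssim\gamma_j,\\
2^j|\nabla^2P_jh_j|+|\nabla(P_j-P_{j-1})h_j|+2^{-j}|(P_j-P_{j-1})h_j|\lesssim\beta_j.
\end{gathered}
\end{equation}
For the last term, we used that $\phi_0-\phi_{-1}$ is the divergence of $-\int_{1/2}^1s^{-d-1}x\,\phi(x/s)\,ds$. This vector field is odd, so it has mean zero.

Let $\pi$ be the nearest point projection of $\R^{1+d}$ onto the closed ball centered at $0$ with a small radius $c_0$. Define $\xi_j=(\xi_j^0,\dots,\xi_j^d)$ by
\[
\xi_j:=(1,0)+\pi(\tau_j),\qquad\text{where }\tau_j:=\big(-\diver P_jq^0_j,\ \nabla P_j\bar v_j^0\big).
\]
The map $\pi$ is $1$-Lipschitz, and $|\pi(\tau)-\tau|\le|\tau|^2/c_0$. So \eqref{Ph} and the bound on $\nabla(h_j-h_{j-1})$ give
\begin{equation}\label{xi}
\begin{gathered}
|\xi_j-(1,0)|\lesssim\gamma_j,\qquad|\xi_j-(1,0)-\tau_j|\lesssim\gamma_j^2,\\
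2^j|\nabla\xi_j|+|\xi_j-\xi_{j-1}|\lesssim\epsilon_j.
\end{gathered}
\end{equation}
We set
\[
G_j:=\sum_{l=0}^d\xi_j^l\,P_jv^l,\qquad G:=\sum_j\Theta_jG_j,\qquad\xi:=\sum_j\Theta_j\xi_j,\qquad V:=\sum_{l=0}^d\xi^lV^l.
\]
Since $v^0\approx|t|$ and $|v^l|\lesssim|t|$, we can fix $c_0$ so that $G\approx|t|$. Only $\Theta_j$ and $\Theta_{j+1}$ are nonzero on $S_j$. Hence
\begin{equation}\label{xi2}
|\xi(x,t)-\xi_j(x)|+|t||\nabla\xi(x,t)|\lesssim\epsilon_j(x)+\epsilon_{j+1}(x)\qquad\text{for }t\in S_j.
\end{equation}

For functions indexed by $j$, write $F_j\equiv F_j'$ if $x\mapsto\|(F_j-F_j')(x,\cdot)\|_j^*$ is a Carleson sequence. By \eqref{tame}, $P_jU\equiv U\equiv P_{j-1}U$ for each of the functions $U$ above. We split $v^l=\bar v_j^l+(v^l-\bar v_j^l)$, and use \eqref{tame2} and \eqref{Ph}. This gives
\[
\nabla P_jv^l\equiv(\nabla P_j\bar v^l_j,\nabla_tv^l),\qquad2^{-j}(P_j-P_{j-1})v^l\equiv0.
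\]
By \eqref{Ph} and \eqref{xi}, $\sum_l\xi_j^l\nabla P_j\bar v_j^l=(\xi_j^1,\dots,\xi_j^d)+O(\gamma_j^2)$. Using \eqref{xi} once more, we obtain
\[
\nabla G_j\equiv\sum_l\xi_j^lY^l,\qquad2^{-j}(G_j-G_{j-1})\equiv0.
\]
Since $\nabla G=\sum_j\Theta_j\nabla G_j+\sum_j(G_{j-1}-G_j)\nabla\zeta_{j-1}$, we conclude that
\begin{equation}\label{gradG}
\nabla G-\sum_l\xi^lY^l\in CM\qquad\text{and}\qquad\|\nabla G(x,\cdot)\|_j\lesssim1.
\end{equation}
Together with \eqref{AB}, this gives $(\A')^T\nabla G-w^{-1}V\in CM$. So $G$ is an approximate Green function for $\A'$, provided that $V$ is almost divergence free.

\medskip
\noindent{\bf Step 4: The flux of $V$.} We check the hypotheses of Lemma \ref{lemFlux}. We have $\int_{S_i}|V^l|\,dt\lesssim2^i$, so $V$ is integrable on bounded sets. By \eqref{N},
\[
\diver V=\sum_l\big(\nabla\xi^l\cdot V^l+\xi^l\diver_xH^l\big)\quad\text{in }\Omega.
\]
Thus $|t|w^{-1}\diver V\in CM$, by \eqref{xi2} and \eqref{tame2}.

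Let $Q\in\D_j$, and let $f$ be as in the definition of $\nu_Q$. Then $|f|+2^j|\nabla f|\lesssim1$. Set $J:=j+2$, $\Delta:=\Delta(x_Q,2^J)$, $f_0:=f(\cdot,0)$, and
\[
\mathcal E_Q:=\sum_{i\le J+1}2^{i-j}\int_\Delta\epsilon_i.
\]
Fix $x\in\Delta(x_Q,2^j)$, and let $V_*:=\sum_l\xi_J^l(x)V^l$. By \eqref{xi} and \eqref{xi2},
\begin{equation}\label{f1}
\begin{split}
\Big|\int_\Omega(V-V_*)\cdot\nabla f\Big|&\lesssim\sum_{i\le J}2^{i-j}\int_\Delta\sup_{t\in S_i}|\xi(y,t)-\xi_J(x)|\,dy\\
&\lesssim\mathcal E_Q+\int_\Delta|\xi_J(y)-\xi_J(x)|\,dy.
\end{split}
\end{equation}
By \eqref{N},
\begin{equation}\label{f2}
\int_\Omega V_*\cdot\nabla f+\int f_0=(1-\xi_J^0(x))\int f_0+\sum_l\xi_J^l(x)\int_\Omega H^l\cdot\nabla_xf.
\end{equation}
On $\Delta\times S_i$ we have $|f-f_0|\lesssim2^{i-j}$. An integration by parts in the first variable and \eqref{tame2} therefore give
\[
\Big|\int_\Omega H^l\cdot\nabla_xf-\int q_J^l\cdot\nabla f_0\Big|\le\sum_{i\le J}\int_\Delta\int_{S_i}|f-f_0|\,|\diver_xH^l|\lesssim\mathcal E_Q.
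\]
A fixed multiple of $2^{-jd}f_0$ belongs to $\F_J(x)$, so $|\int q_J^l\cdot\nabla f_0|\lesssim2^{jd}\gamma_J(x)$. By \eqref{xi}, and up to an error $O(\mathcal E_Q+2^{jd}\gamma_J(x)^2)$, the right-hand side of \eqref{f2} is thus
\[
\diver P_Jq_J^0(x)\int f_0+\int q_J^0\cdot\nabla f_0=\int q_J^0\cdot\nabla\Big[f_0-\phi_J(x-\cdot)\int f_0\Big].
\]
The function in brackets has mean zero; this is the reason for our choice of $\xi^0_J$. So the last integral is $O(2^{jd}\beta_J(x))$.

We add these estimates and average over $x\in\Delta(x_Q,2^j)$. The last term of \eqref{f1} is controlled by the Poincar\'e inequality and \eqref{xi}. We obtain $\nu_Q\lesssim2^{-jd}\mathcal E_Q$, and then
\[
\nu_Q^2\,\ell(Q)^d\lesssim\sum_{i\le j+3}2^{i-j}\int_{\Delta(x_Q,2^{j+2})}\epsilon_i^2.
\]
Hence $(\nu_Q)$ is a Carleson family, and $V$ is almost divergence free. This completes case (a).

\medskip
\noindent{\bf Step 5: The remaining rows.} In cases (b) and (c), $(\gamma_j)$ is a Carleson sequence. So \eqref{xi} and \eqref{gradG} give $\nabla G-Y^0\in CM$. We claim that $(\A^0-\A')^TY^0=0$. For the first choice of $\cR$, the two matrices have the same last $k$ rows, and $Y^0=(0,\nabla_tv^0)$. In the radial case, $\B_4=\wt h(x,|t|)I_k$ for a scalar function $\wt h$. By uniqueness, $v^0=c_k\int_0^{|t|}\wt h(x,s)^{-1}ds$ for a dimensional constant $c_k$. So $Y^0$ is parallel to $\nabla|t|$, and $(\A^0-\A')^T\nabla|t|=0$.

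It follows that $(\A^0-\A')^T\nabla G\in CM$. Thus $G$ is also an approximate Green function for $\A^0$.
\end{proof}

\section{Proof of Theorem \ref{Main3}}\label{S5}

We construct an approximate Green function for the matrix $w^{-1}D_\beta^{1-k}\A$, and conclude by Lemma \ref{lemCME} and Theorem \ref{ThCME}.

\medskip
\noindent{\bf Step 1: Flat approximations.} This step is standard; compare with \cite{To,DFM2,F2}. A flat measure is a measure $c\mathcal H^d|_P$, where $c>0$ and $P$ is an affine $d$-plane. Set
\[
\dist_{x,r}(\mu,\mu'):=r^{-d-1}\sup\Big\{\Big|\int f\,d(\mu-\mu')\Big|:\ f\text{ is $1$-Lipschitz, $f=0$ outside }B(x,r)\Big\},
\]
and let $\alpha_\sigma(x,r)$ be the infimum of $\dist_{x,r}(\sigma,\mu)$ over the flat measures $\mu$. These numbers are bounded. Tolsa proved \cite[Theorem 1.2]{To} that uniform rectifiability implies
\begin{equation}\label{Tolsa}
\int_0^r\int_{B}\alpha_\sigma(y,s)^2\,d\sigma(y)\frac{ds}s\lesssim r^d
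\end{equation}
for the balls $B$ of radius $r$ centered on $\Gamma$. We also use an elementary fact (see \cite[Section 3]{To}). If two flat measures $\mu,\mu'$ have densities $c,c'\approx1$, and their planes $P,P'$ meet $B(x,r/2)$, then
\begin{equation}\label{flat}
\dist_{x,r}(\mu,\mu')\approx|c-c'|+r^{-1}\sup_{P'\cap B(x,r)}\dist(\cdot,P).
\end{equation}
In particular, $\dist_{x,R}(\mu,\mu')\lesssim\dist_{x,r}(\mu,\mu')$ for $R\ge r$.

For each $Q$, let $r_Q:=10\Lambda\ell(Q)$, $\A_Q:=\fint_{W_Q}\A$, and
\[
e_Q:=\sum_{i\ge0}2^{-\beta i}\alpha_\sigma(x_Q,2^ir_Q)+\Big(\fint_{W_Q^*}|\A-\A_Q|^2\Big)^{1/2}.
\]
This is a Carleson family. Indeed, by \eqref{Tolsa}, $(\alpha_\sigma(x_Q,2^ir_Q))_Q$ is a Carleson family with constant $O(1+i)$. By Harnack chains, the last term is at most a constant times the $L^2$ average of the function \eqref{wDKP} on a larger Whitney region.

For $i\ge0$, choose a flat measure $\mu^i$ with density $\approx1$, whose plane meets $B(x_Q,2^{i-1}r_Q)$, and such that $\dist_{x_Q,2^ir_Q}(\sigma,\mu^i)\lesssim\alpha_\sigma(x_Q,2^ir_Q)$. A minimizer works if this number is small, and any plane through $x_Q$ works otherwise. Write $\mu_Q:=\mu^0=c_Q\mathcal H^d|_{P_Q}$. By \eqref{flat} and the triangle inequality,
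\begin{equation}\label{far}
\dist_{x_Q,2^ir_Q}(\sigma,\mu_Q)\lesssim\sum_{m=0}^i\alpha_\sigma(x_Q,2^mr_Q).
\end{equation}
We call $Q$ {\em good} if $e_Q$ is less than a small constant. In that case $\dist(X,P_Q)\approx\ell(Q)$ for $X\in W_Q$. We cut the kernel $|X-y|^{-d-\beta}$ smoothly into dyadic annuli, and apply \eqref{far} to each piece. For $X\in W_Q$ we get
\[
\big|D_\beta(X)^{-\beta}-C_\beta c_Q\dist(X,P_Q)^{-\beta}\big|\lesssim e_Q\ell(Q)^{-\beta},
\]
where $C_\beta=\int_{\R^d}(1+|y|^2)^{-(d+\beta)/2}dy$. So the constant elliptic matrix $M_Q:=(C_\beta c_Q)^{(k-1)/\beta}\A_Q$ satisfies
\begin{equation}\label{MQ}
\Big(\fint_{W_Q}\big|D_\beta^{1-k}\A-\dist(\cdot,P_Q)^{1-k}M_Q\big|^2\Big)^{1/2}\lesssim e_Q\ell(Q)^{1-k}.
\end{equation}

\medskip
\noindent{\bf Step 2: Local models.} A {\em model} is a triple $\mathfrak m=(P,c,M)$, where $P$ is a $d$-plane, $c\approx1$, and $M$ is a constant elliptic matrix. In orthonormal coordinates where $P=\{t=0\}$, we set
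\[
G_{\mathfrak m}:=c\,g_{M_4}(t),\qquad V_{\mathfrak m}:=|t|^{1-k}M^T\nabla G_{\mathfrak m}.
\]
By the uniqueness of $g_{M_4}$, this does not depend on the coordinates. Interior regularity gives $|\nabla G_{\mathfrak m}|+|t||\nabla^2G_{\mathfrak m}|\lesssim1$. By Lemma \ref{lemT},
\begin{equation}\label{divVm}
\int_{\R^n}V_{\mathfrak m}\cdot\nabla f=-c\int_Pf\,d\mathcal H^d\qquad\text{for }f\in C_c^\infty(\R^n).
\end{equation}
If $\mathfrak m'=(P,c',M')$ has the same plane, Corollary \ref{corStab} and interior regularity give
\begin{equation}\label{same}
|t|^{-1}|G_{\mathfrak m}-G_{\mathfrak m'}|+|t|^{k-1}|V_{\mathfrak m}-V_{\mathfrak m'}|\lesssim|c-c'|+|M-M'|.
\end{equation}

If $Q$ is good, let $G_Q$ and $V_Q$ be associated to the model $(P_Q,c_Q,M_Q)$. Otherwise, let $G_Q:=\ell(Q)$ and $V_Q:=0$. In both cases we have $G_Q\approx\ell(Q)$, $|\nabla G_Q|\lesssim1$, $|V_Q|\lesssim w$, and $\diver V_Q=0$ on $W_Q$. Moreover, $\int_{\Lambda B_Q}|V_Q|\lesssim\ell(Q)^{d+1}$.

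We say that $Q'$ is a neighbor of $Q$ if their generations differ by at most one and $|x_Q-x_{Q'}|\le20\ell(Q)$. For such a pair, put $\ell:=\ell(Q)$ and $e:=e_Q+e_{Q'}$. We claim that
\begin{gather}
\ell^{-1}|G_Q-G_{Q'}|+\ell^{k-1}|V_Q-V_{Q'}|\lesssim e\qquad\text{on }W_Q\cap W_{Q'},\label{strong}\\
\Big|\int(V_Q-V_{Q'})\cdot F\Big|\lesssim e\,\ell^{d+2}\|\nabla F\|_\infty\qquad\text{for }F\in C_c^1(B_Q,\R^n).\label{weak}
\end{gather}
If one of $Q,Q'$ is not good, then $e\gtrsim1$ and the claim follows from the size bounds. Otherwise \eqref{flat} gives $|c_Q-c_{Q'}|+|M_Q-M_{Q'}|\lesssim e$. It also provides a rigid motion $\rho$, with linear part $O$, such that $\rho(P_{Q'})=P_Q$, $|O-I|\lesssim e$, and $|\rho(X)-X|\lesssim e\ell$ on $\Lambda B_Q$.

Let $\mathfrak m':=(P_Q,c_{Q'},OM_{Q'}O^T)$. By \eqref{same}, both estimates hold with $(G_{\mathfrak m'},V_{\mathfrak m'})$ in place of $(G_{Q'},V_{Q'})$. Next, $G_{\mathfrak m'}\circ\rho=G_{Q'}$ and $V_{\mathfrak m'}\circ\rho=OV_{Q'}$. The mean value theorem then gives \eqref{strong}. The identity
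\[
\int(V_{\mathfrak m'}-V_{Q'})\cdot F=\int V_{Q'}\cdot(O^TF\circ\rho-F)
\]
gives \eqref{weak}.

\medskip
\noindent{\bf Step 3: Gluing.} The functions $\chi_Q:=\Theta_j\psi_Q$, for $Q\in\D_j$ and $j\in\Z$, form a partition of unity of $\Omega$. Set
\[
G:=\sum_Q\chi_QG_Q,\qquad V:=\sum_Q\chi_QV_Q.
\]
Then $G\approx\delta$, $|\nabla G|\lesssim1$, and $|V|\lesssim w$. At a point where $\chi_{Q'}\ne0$,
\[
\nabla G-\sum_Q\chi_Q\nabla G_Q=\sum_Q(G_Q-G_{Q'})\nabla\chi_Q,\qquad\diver V=\sum_Q(V_Q-V_{Q'})\cdot\nabla\chi_Q.
\]
By \eqref{strong} and \eqref{MQ}, the three functions
\begin{equation}\label{three}
\nabla G-\sum_Q\chi_Q\nabla G_Q,\qquad\delta w^{-1}\diver V,\qquad w^{-1}\big(D_\beta^{1-k}\A^T\nabla G-V\big)
\end{equation}
are therefore in $CM$. It remains to estimate the numbers $\nu_R$ of Lemma \ref{lemFlux}.

Let $R\in\D_j$, and let $f$ be as in the definition of $\nu_R$. Choose $J=j+C$ so that $\zeta_J=1$ on $B_R$. Put $V_{(i)}:=\sum_{Q\in\D_i}\psi_QV_Q$. A summation by parts gives, on $B_R$,
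\begin{align*}
V&=V_{(J)}+\sum_{i<J}\zeta_i\big(V_{(i)}-V_{(i+1)}\big)\\
&=V_{(J)}+\sum_{i<J}\ \sum_{Q\in\D_i,\,Q'\in\D_{i+1}}\zeta_i\psi_Q\psi_{Q'}(V_Q-V_{Q'}).
\end{align*}
The $i$-th term has norm $O(2^i2^{jd})$ in $L^1(B_R)$, so we can integrate term by term. We apply \eqref{weak} to $F=\zeta_i\psi_Q\psi_{Q'}\nabla f$, for which $|\nabla F|\lesssim2^{-i-j}$.

For $V_{(J)}$, fix $Q_0\in\D_J$ such that $B_{Q_0}$ meets $B_R$. On $B_R$ we have $V_{(J)}=V_{Q_0}+\sum_{Q\in\D_J}\psi_Q(V_Q-V_{Q_0})$, and the sum is again controlled by \eqref{weak}. Finally,
\[
\Big|\int V_{Q_0}\cdot\nabla f+\int f\,d\sigma\Big|\lesssim e_{Q_0}2^{jd}.
\]
This follows from \eqref{divVm} if $Q_0$ is good, and it is trivial otherwise. Altogether,
\[
\nu_R\lesssim\sum_{Q:\ \ell(Q)+|x_Q-x_R|\le C\ell(R)}\Big(\frac{\ell(Q)}{\ell(R)}\Big)^{d+1}e_Q.
\]
The coefficients of the $e_Q$ have a bounded sum. By the Cauchy--Schwarz inequality,
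\[
\nu_R^2\,\ell(R)^d\lesssim\sum_{Q:\ \ell(Q)+|x_Q-x_R|\le C\ell(R)}\frac{\ell(Q)}{\ell(R)}\,e_Q^2\,\ell(Q)^d.
\]
Each $Q$ appears for a bounded number of $R$ in each generation. So $(\nu_R)$ is a Carleson family, and $V$ is almost divergence free. By \eqref{three}, $G$ is the required function.

\medskip
\noindent{\bf Step 4: The flat case.} Let $\Gamma=\R^d$ with the Lebesgue measure, so that $D_\beta$ is a multiple of $|t|$. Assume \eqref{wDKP} only for $(\A_3,\A_4)$. We apply the construction above to the matrix \eqref{Aprime} with $(\A_3',\A_4')=(\A_3,\A_4)$, and we take $P_Q=\R^d$ for all $Q$. Then $\nabla_xG_Q=0$, so $\nabla_xG\in CM$ by \eqref{three}. Hence $(\A-\A')^T\nabla G\in CM$, and $G$ is an approximate Green function for $\A$. \qed

\section{Proof of Theorem \ref{Main2}}\label{S6}

We first work in the half-plane, with $z=x+it$. As in \cite{CFK}, the operator comes from a quasiconformal map. As in \cite{MM}, the singular measure is a kind of Riesz product. The new point is the design of the factors.

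Identify $\R^2$ with $\mathbb C$. For $F=H+iG$,
\[
2i\bar\partial F=(i\partial_x-\partial_t)F=(-H_t,H_x)-\nabla G.
\]
Suppose that two complex-valued functions $r_1,r_2$ satisfy
\begin{equation}\label{Belt}
2i\bar\partial F=G_xr_1+G_tr_2,\qquad G=\im F.
\end{equation}
Let $A$ be the $2\times2$ matrix such that the rows of $A-I$ are $r_1$ and $r_2$. Then $A^T\nabla G=(-H_t,H_x)$, and so $\diver A^T\nabla G=0$.

\begin{lemma}\label{lemBlock}
Let $p\in\{1,2\}$, let $\ve>0$ be small, and let $N:=\log(1/\ve)$. There are smooth functions $F,r_1,r_2$ on $\{t\ge0\}$ that satisfy \eqref{Belt} and the following properties, with constants independent of $\ve$.
\begin{enumerate}[\em (1)]
\item The functions $F-z$, $r_1$, $r_2$ are $2\pi$-periodic in $x$. Moreover, $F$ is real on $\R$, and $F=z$ for $t\ge2N$.
\item The quantities $|DF-I|$, $|r_1|$, $|r_2|$ are at most $1/10$. The functions $r_1,r_2$ are supported in $\{\ve^{1/2}\le t\le2N\}$, and $r_1=0$ if $p=1$.
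\item $t|\partial_xr_2|\lesssim\ve$.
\item $\fint_0^{2\pi}F_x(x,0)^{1/2}\,dx\le1-c\,\ve^2N^{p+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa:=\ve N$. Fix a smooth function $\theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We have $\sqrt{1+s}\le1+s/2-s^2/10$ for $|s|\le1/10$. So (4) follows from (1), (2), and
\begin{equation}\label{gain}
\fint_0^{2\pi}|F_x(x,0)-1|^2\,dx\gtrsim\ve^2N^{p+1}.
\end{equation}

\noindent{\bf Case 1: $p=1$.} Let $q(t):=\kappa\,\theta(3+4N^{-1}\log t)$. Then $q=\kappa$ for $t\le\ve^{1/2}$, $q=0$ for $t\ge\ve^{1/4}$, and $t|q'|\lesssim\ve$. Set
\[
F:=z+\kappa\,\theta(t/N)e^{iz}+q(t)e^{-iz}.
\]
We have $|DF-I|+|\partial_xDF|\lesssim\ve^{1/2}$. Equation \eqref{Belt} holds with $r_1:=0$ and
\[
r_2:=-\frac{\ve\,\theta'(t/N)e^{iz}+q'(t)e^{-iz}}{G_t}.
\]
Properties (2) and (3) follow, since $te^{-t}\le1$. On the real line $F=x+2\kappa\cos x$, which gives (1) and \eqref{gain}.

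\medskip
\noindent{\bf Case 2: $p=2$.} We first create a slope $G_x\approx\kappa\cos x$. We then use $r_1$ to convert this slope into oscillations at about $N$ different frequencies.

Fix $\chi\in C_c^\infty((\frac1{10},\frac12))$ with $\chi=1$ on $[\frac15,\frac25]$, and let $q(t):=\kappa\,\chi(N^{-1}\log(1/t))$. Then $q$ is supported in $[\ve^{1/2},\ve^{1/10}]$, $q=\kappa$ on $[\ve^{2/5},\ve^{1/5}]$, and $t|q|+t|q'|\lesssim\ve$. Let $\lambda$ range over the powers of $4$ in $[2\ve^{-1/5},\ve^{-2/5}]$; their number is comparable to $N$. Define
\begin{gather*}
U:=\sum_\lambda\lambda^{-1}\theta(\lambda t)\sin(\lambda z),\\
Z:=2i\bar\partial U=-\sum_\lambda\theta'(\lambda t)\sin(\lambda z),\qquad W:=\im U_x=\sum_\lambda\theta(\lambda t)\im\cos(\lambda z).
\end{gather*}
These functions vanish for $t\ge\ve^{1/5}$, and $q=\kappa$ on the support of $Z$. Since $|\im\cos(\lambda z)|\le\sinh(\lambda t)$, we have
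\begin{equation}\label{UZW}
\begin{gathered}
|U|\lesssim\ve^{1/5},\qquad|\nabla U|\lesssim N,\qquad|\nabla^2U|\lesssim\min\{\ve^{-2/5},t^{-1}\},\\
|Z|+|W|+t|Z_x|+t|W_x|\lesssim1.
\end{gathered}
\end{equation}
Fix a constant $c_1>0$, independent of $\ve$, so small that $c_1|W|\le\frac12$ and $c_1|Z|\le\frac1{20}$. Set
\[
F:=z+iq(t)\sin x+c_1\kappa\,U\cos z,\qquad r_1:=\frac{c_1Z}{1+c_1W}.
\]
Then $|r_1|\le1/10$, $t|\partial_xr_1|\lesssim1$, and $|DF-I|+|\partial_xDF|\lesssim\ve^{1/2}$. We compute
\begin{align*}
2i\bar\partial F&=-q\cos x-iq'\sin x+c_1\kappa Z\cos z,\\
G_x&=(q+c_1\kappa W)\cos x+c_1\kappa E,
\end{align*}
where $E:=\im\big(U_x(\cos z-\cos x)-U\sin z\big)$. We define $r_2$ by \eqref{Belt}. Since $q=\kappa$ on the support of $r_1$, the main terms cancel, and
\[
G_tr_2=-q\cos x-iq'\sin x+E',\qquad E':=c_1\kappa\big(Z(\cos z-\cos x)-r_1E\big).
\]
The function $\cos z-\cos x$ and its $x$-derivative are $O(t)$ for $t\le1$. So \eqref{UZW} gives $|E'|+t|\partial_xE'|\lesssim\kappa N\ve^{1/5}\lesssim\ve$. Hence $|r_2|\lesssim\ve^{1/2}$, and (1)--(3) hold. Finally,
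\[
F(x,0)=x+\frac{c_1\kappa}2\sum_\lambda\frac{\sin((\lambda+1)x)+\sin((\lambda-1)x)}\lambda.
\]
The frequencies are distinct, so the left-hand side of \eqref{gain} is comparable to $\kappa^2N=\ve^2N^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
{\bf Step 1: Choice of the parameters.} Note that $\Phi(0)=0$. Let $C_0$ be a large constant, fixed in Step 4. By assumption, there are small numbers $s_\nu\to0$ such that $\Phi(C_0s_\nu)\le2^{-\nu}s_\nu^2\log^p(1/s_\nu)$. We form a sequence $(\ve_m)$ by repeating each $s_\nu$ exactly $\lceil s_\nu^{-2}\log^{-p-1}(1/s_\nu)\rceil$ times. With $N_m:=\log(1/\ve_m)$, we get
\begin{equation}\label{sums}
\sum_mN_m\Phi(C_0\ve_m)<\infty,\qquad\sum_m\ve_m^2N_m^{p+1}=\infty.
\end{equation}
Let $(F_m,r_{1,m},r_{2,m})$ be given by Lemma \ref{lemBlock} with $\ve=\ve_m$.

\medskip
\noindent{\bf Step 2: Composition.} We choose inductively small numbers $\rho_m$, which are inverses of integers. We set
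\[
f_m(z):=\rho_mF_m(z/\rho_m),\qquad K_m:=f_1\circ\dots\circ f_m,\qquad\Sigma_m:=\{\ve_m^{1/2}\rho_m\le t\le2N_m\rho_m\},
\]
and $K_0(z):=z$. We require $4N_m\rho_m<\ve_{m-1}^{1/2}\rho_{m-1}$, so that no layer $\R\times S_j$ meets two of the strips $\Sigma_m$.

Each $f_m$ is a diffeomorphism of the closed half-plane. It is the identity above $\Sigma_m$, and it is holomorphic below $\Sigma_m$. By induction, $K_m=K_{m-1}$ above $\Sigma_m$, and $K_m$ is holomorphic below $\Sigma_m$. Moreover, $K_m-z$ is $2\pi$-periodic, and $K_m'>0$ on $\R$.

Consequently, for $0\le t\le2N_m$ and $\rho_m$ small, $K_{m-1}'(\rho_mF_m(z))$ is a positive multiple of $1+is(z)$, where $s$ is real and tends to $0$ in $C^1$ as $\rho_m\to0$. Write $F_m=H+iG$. By the chain rule, the map $z\mapsto K_m(\rho_mz)$ satisfies \eqref{Belt} in $\{0\le t\le2N_m\}$, with coefficients $r_{1,m}$ and
\[
\wt r_{2,m}:=\frac{(1+is)(G_xr_{1,m}+G_tr_{2,m})-(G_x+sH_x)r_{1,m}}{G_t+sH_t}.
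\]
This function is supported in $\{\ve_m^{1/2}\le t\le2N_m\}$, and it tends to $r_{2,m}$ in $C^1$ as $\rho_m\to0$. We take $\rho_m$ so small that $|\wt r_{2,m}|\le1/5$ and $t|\partial_x(\wt r_{2,m}-r_{2,m})|\le\ve_m$. Define
\[
r_1(z):=\sum_mr_{1,m}(z/\rho_m),\qquad r_2(z):=\sum_m\wt r_{2,m}(z/\rho_m),
\]
and let $A=(a_{ij})$ be the associated matrix. It is smooth in $\{t>0\}$, and $|A-I|\le1/2$. It equals $I$ outside the strips, and
\begin{equation}\label{r2}
t|\partial_xr_2|\lesssim\ve_m\quad\text{in }\Sigma_m.
\end{equation}

\medskip
\noindent{\bf Step 3: The limit is singular.} On $\R$ we have $K_m'(x)=K_{m-1}'(f_m(x))\,F_m'(x/\rho_m)$. Let $I_m:=\fint_0^{2\pi}(K_m')^{1/2}$. As $\rho_m\to0$, the map $K_m$ tends uniformly to $K_{m-1}$, and $I_m$ tends to $I_{m-1}\fint_0^{2\pi}(F_m')^{1/2}$. So we can ensure that
\[
I_m\le\Big(1-\frac c2\,\ve_m^2N_m^{p+1}\Big)I_{m-1}.
\]
Then $I_m\to0$ by \eqref{sums}.

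Once $K_m$ is fixed, choose a partition $\mathcal P_m$ of $[0,2\pi]$ into intervals such that
\begin{equation}\label{part}
\sum_{J\in\mathcal P_m}\big(|J|\,|K_m(J)|\big)^{1/2}<7I_m.
\end{equation}
Take the subsequent parameters $\rho_{m+1},\rho_{m+2},\dots$ so small that the maps $K_m$ converge uniformly to a map $K$, and that \eqref{part} remains true with $K$ in place of $K_m$. The restriction of $K$ to $\R$ is continuous and nondecreasing; let $\mu$ be its Stieltjes measure. By the Cauchy--Schwarz inequality, the density of the absolutely continuous part of $\mu$ satisfies $\int_0^{2\pi}(d\mu/dx)^{1/2}dx\le7I_m$ for every $m$. Hence $\mu$ is singular.

Let $G_\infty:=\im K$. On each compact subset of $\{t>0\}$ we have $K=K_m$ for large $m$. So $G_\infty$ is a positive solution of $\diver A^T\nabla G_\infty=0$, and it vanishes continuously on $\R$.

Each $K_m$ satisfies \eqref{Belt} with coefficients bounded by $1/5$, so $|\bar\partial K_m|\le\frac12|\partial K_m|$. After reflection across $\R$, the $K_m$ are uniformly quasiconformal homeomorphisms of the plane. They are therefore uniformly quasisymmetric \cite[Chapter 3]{AIM}. In the limit, we obtain
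\begin{equation}\label{qs}
G_\infty(x,r)\le|K(x+ir)-K(x)|\lesssim|K(x+r)-K(x)|=\mu([x,x+r]).
\end{equation}

\medskip
\noindent{\bf Step 4: Conclusion in all dimensions.} We use the radial lifting described in the introduction of \cite{F1}. Let $\vartheta$ be the column vector $t/|t|$, and set
\[
\A(x,t):=\begin{pmatrix}\operatorname{diag}(a_{11},1,\dots,1)&a_{12}\,e_1\vartheta^T\\ a_{21}\,\vartheta e_1^T&a_{22}I_k\end{pmatrix},\qquad a_{ij}=a_{ij}(x_1,|t|).
\]
This matrix is smooth in $\Omega$ and elliptic. Its last $k$ rows depend on $x$ only through $r_2$, and so does the whole matrix if $p=1$. The strip $\Sigma_m$ meets $O(N_m)$ dyadic layers. By \eqref{r2}, the argument of $\Phi$ in \eqref{cost} is at most $C_0\ve_m$ on these layers, for a constant $C_0$ that depends only on $n$. It vanishes on the layers that meet no strip. So \eqref{cost} follows from \eqref{sums}.

The function $G_\infty(x_1,|t|)$ is a positive solution of $L^*u=0$ that vanishes continuously on $\R^d$. By Caccioppoli's inequality applied to its truncations, it has locally finite energy up to the boundary and zero trace. So it is a Green function with pole at infinity. For $Y=(y,s)\in\Omega$, $x\in\Delta(y,2|s|)$, and $0<r<|s|$, \cite[Lemma 2.9]{F1} gives
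\[
\omega_L^Y(\Delta(x,r))\approx\Big(\frac r{|s|}\Big)^{d-1}\frac{G_\infty(x_1,r)}{G_\infty(y_1,|s|)}.
\]
Let $\wt\mu:=\mu\otimes\mathcal L^{d-1}$. By \eqref{qs}, $\omega_L^Y(\Delta(x,r))\le C_Y\,\wt\mu(\Delta(x,2r))$. Covering compact sets by small balls with bounded overlap, we deduce that $\omega_L^Y\ll\wt\mu$ on $\Delta(y,|s|)$. The elliptic measures with different poles are mutually absolutely continuous, so $\omega_L^Y\ll\wt\mu$ on all of $\R^d$. Since $\wt\mu$ is singular with respect to the Lebesgue measure, so is $\omega_L^Y$.
\end{proof}

\end{document}
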